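\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\tX}{\widetilde{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\title[Generic vector bundles and the Ulrich problem]{Relatively generic vector bundles and the Ulrich problem for normal surface singularities}
\author{Claude}
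\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the cohomology of relatively generic vector bundles with fixed determinant on a resolution of an arbitrary normal surface singularity. We deduce that every complete local ring of dimension two, in any characteristic, has a maximal Cohen--Macaulay module whose multiplicity is less than twice its number of generators. The constant two is optimal, already for Gorenstein normal complex surface singularities. We also prove that a normal surface singularity has an Ulrich module of rank two if its maximal ideal cycle is numerically $0$-connected. This condition is necessary for an Ulrich module of any rank to exist when the blow up of the maximal ideal has rational singularities. All elliptic singularities have Ulrich modules, while generic singularities with rational homology sphere link need not have any.
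\end{abstract}

\maketitle

\section{Introduction}

The cohomology of a line bundle on a resolution $\tX$ of a normal surface singularity usually depends on the analytic structure. For rational homology sphere links, Nagy and N\'emethi \cite{NN1} showed that it is topological when the line bundle is generic. Nagy \cite{N} extended their formula to line bundles which are generic among those with a given restriction to a subcycle. In this article we develop the theory in higher rank and use it to construct modules over the local ring.

For a maximal Cohen--Macaulay (MCM) module $M$ over a local ring $(R,\m)$, the minimal number of generators $\nu(M)$ is at most the multiplicity $e(M)$. If $M\neq0$ and equality holds, then $M$ is an \emph{Ulrich module}. Ulrich \cite{U} proved that MCM modules of positive rank with $e(M)<2\nu(M)$ test the Gorenstein property, and he asked whether every Cohen--Macaulay ring has a module with $e(M)=\nu(M)$. Modules with $e(M)\le c\,\nu(M)$ are studied in \cite{CCLTY} under the name $c$-Ulrich.

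Ulrich modules exist over rings of minimal multiplicity \cite{BHU} and over strict complete intersections \cite{HUB}. After the non-Cohen--Macaulay counterexamples of Yhee \cite{Y}, Iyengar, Ma, Walker and Zhuang \cite{IMWZ} found Gorenstein normal surface singularities without Ulrich modules. Their obstruction applies when the exceptional divisor of the blow up of $\m$ is a proper multiple of an effective Cartier divisor. In the other direction, Iyengar, Ma and Walker \cite{IMW2} proved existence for complete equidimensional rings of dimension two when this divisor is geometrically reduced.

We address two questions left by these results. How close to Ulrich can a module be on an arbitrary surface singularity? What decides existence between the two known cases?

\medskip

We work in any characteristic, with no assumption on the link; the conventions are in section 2. Fix a vector bundle $G_0$ of rank $r\geq 2$ on $\tX$ and a cycle $Z_1\geq0$. Let $\cP$ be the set of rank $r$ bundles $G$ with $\det G\cong\det G_0$ and $G|_{Z_1}\cong G_0|_{Z_1}$. For a cycle $l\ge0$ write $(l)_1=\min(l,Z_1)$.

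\begin{theorem*}\textbf{A}
For every $G\in\cP$, every cycle $Z\geq 0$ and every line bundle $\cL$ on $\tX$ one has
\[
h^0(Z,G\otimes\cL)\geq\max_{0\leq l\leq Z}\big\{\chi(Z-l,G_0\otimes\cL(-l))+h^1((Z-l)_1,G_0\otimes\cL(-l))\big\}.
\]
Given finitely many pairs $(Z,\cL)$, there is a bundle $G\in\cP$ for which equality holds for all of them.
\end{theorem*}

The next two theorems answer the first question completely.

\begin{theorem*}\textbf{B}
1) Every normal surface singularity $(R,\m)$ has an MCM module $M$ of rank two such that
\[
e(I,M)<2\,\ell(M/IM)\qquad\text{for every $\m$-primary ideal }I.
\]

2) Every complete Noetherian local ring of dimension two has an MCM module satisfying these inequalities. In particular it has an MCM module with $e(M)<2\nu(M)$.
\end{theorem*}

\begin{theorem*}\textbf{C}
For every $c<2$ there is a Gorenstein normal complex surface singularity on which every nonzero MCM module, of any rank, satisfies $e(M)>c\,\nu(M)$.
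\end{theorem*}

For the second question take a resolution on which $\m\cO_{\tX}=\cO_{\tX}(-Z_{max})$, and set
\[
\kappa=\min_{0\leq l\leq Z_{max}}(l,Z_{max}-l)\ \leq 0.
\]
This number is independent of the resolution, and $\kappa=0$ means that $Z_{max}$ is numerically $0$-connected. Let $Y$ be the blow up of $\m$, and let $q$ be the sum of the geometric genera of the singular points of its normalization.

\begin{theorem*}\textbf{D}
Let $R$ be a normal surface singularity.

1) If $\kappa=0$, then $R$ has an Ulrich module of rank two.

2) If $Y$ is regular in codimension one and $R$ has an Ulrich module, then $\kappa\geq-2q$.

In particular, if $Y$ is regular in codimension one and $q=0$, then $R$ has an Ulrich module if and only if it has one of rank two, if and only if $\kappa=0$.
\end{theorem*}

We do not obtain a criterion valid for all singularities. Example \ref{ex:hyp} shows that the last statement fails if either of its hypotheses is dropped. For generic analytic structures, in the sense of \cite{NN2}, both hypotheses follow from a condition on the graph.

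\begin{theorem*}\textbf{E}
Let $\mathcal T$ be a non-rational resolution graph with rational homology sphere link, and let $Z$ be the largest cycle at which $\chi$ attains its minimum. Assume that $\chi(Z+l)\geq\chi(Z)+3$ for every cycle $l\geq0$ with $(l,Z)<0$. Then a generic complex singularity with graph $\mathcal T$ has an Ulrich module if and only if $(l,Z-l)\geq0$ for all $0\leq l\leq Z$.
\end{theorem*}

\subsection{Motivation and related results}

Lech's inequality in dimension two reads $e(I)\leq 2e(R)\,\ell(R/I)$. Theorem \textbf{B} removes the factor $e(R)$ by replacing $R$ with one module of rank two.

In prime characteristic, modules of large rank with $e(M)<2\nu(M)$ can be obtained from the Frobenius map, using the bound $e_{HK}\geq(e+1)/2$ of Watanabe and Yoshida \cite{WY}. Our construction needs no Frobenius map, and it covers characteristic zero and mixed characteristic. Among rings which are not Cohen--Macaulay, the optimality of the constant $2$ is visible on the rings $k+(u,v)^n\subset k[[u,v]]$, cf. \cite{Y,IMWZ}, whose MCM modules are free over $k[[u,v]]$. The rings of Theorem \textbf{C} have moduli of MCM modules in every rank, and we have to bound all of them uniformly.

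The formula of Theorem \textbf{A} is the one found in \cite[\S5]{N} for line bundles. The proof there uses the Abel map. We use a first order deformation argument, of the kind familiar from Petri maps and from generic vanishing theory \cite{GL}. In rank at least two, unipotent changes of the gluing suffice, and this is why the determinant can be prescribed.

\subsection{Structure of the article}

Section 2 fixes notation and contains a lemma on the intersection lattice. Theorems \textbf{A}--\textbf{E} are proved in sections 3--7 respectively. Section 8 treats elliptic singularities, reduced tangent cones and the Length Conjecture.

\section{Preliminaries}

\subsection{The resolution}

By a \emph{normal surface singularity} we mean a two-dimensional excellent normal local domain $(R,\m,k)$ which has a dualizing complex and an infinite residue field. The local ring of a complex analytic normal surface germ is an example. Over such a ring the MCM modules are the reflexive ones, and $e(I,M)=e(I)\rk M$.

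Let $\tX\to\Spec R$ be a projective resolution \cite{Li2} which is not an isomorphism. Let $E=\sum_vE_v$ be the reduced exceptional curve. We write $\ell$ for length over $R$, and $h^i$ for the length of $H^i$. Degrees, intersection numbers and geometric genera are all measured by these lengths. The functor $H^2$ vanishes on coherent sheaves on $\tX$, so $H^1$ is right exact.

The lattice $L=\bigoplus_v\mathbb Z E_v$ is negative definite, and we put $\|l\|^2=-(l,l)$. A cycle $Z$ is \emph{antinef} if $(Z,E_v)\leq0$ for all $v$. A nonzero antinef cycle is $\geq E$. If $I$ is $\m$-primary and $I\cO_{\tX}=\cO_{\tX}(-Z)$, then $Z$ is antinef and $e(I)=-(Z,Z)$. For intersection theory in this generality see \cite{Li1}.

\subsection{Riemann--Roch}

We regard Chern classes as elements of $L\otimes\Q$. Set $Z_K=-c_1(\omega_{\tX})$ and $\chi(l)=-(l,l-Z_K)/2$. For a bundle $G$ of rank $r$ and a cycle $l\geq0$ we have $\chi(l,G)=r\chi(l)+(c_1(G),l)$. If we write $c_1(G)=-\frac r2(Z_K+A)$ with $A\in L\otimes\Q$, this becomes
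\begin{equation}\label{eq:RR}
\chi(l,G)=-\tfrac r2\,(l,l+A),\qquad \chi(l,G(l))=\tfrac r2\,(l,l-A).
\end{equation}
The cohomology sequence of $0\to G(-l)\to G\to G|_l\to0$ gives
\begin{equation}\label{eq:col}
\ell\big(H^0(G)/H^0(G(-l))\big)=\chi(l,G)+h^1(G)-h^1(G(-l)).
\end{equation}

\subsection{Short cycles}

\begin{definition}
We call $A\in L\otimes\Q$ \emph{short} if $\|A\|\leq\|A+2l\|$ for all $l\in L$. Equivalently, $(l,l+A)\leq0$ for all $l\in L$; that is, $A/2$ lies in the Voronoi cell of $L$.
\end{definition}

\begin{lemma}\label{lem:short}
(a) There is a short cycle $A\in L$ with $A\geq E$.

(b) If $Z\in L$ is antinef, then the minimum of $(l,Z-l)$ over $l\in L$ is attained at some $0\leq l\leq Z$. It is zero if and only if $Z$ is short. It does not change if $Z$ is pulled back under the blow up of a point.
\end{lemma}

\begin{proof}
(a) Take $\sum a_vE_v$ of minimal norm in $E+2L$. All the $a_v$ are odd, so $A=\sum|a_v|E_v$ lies in the same class and $A\geq E$. Its norm is not larger, since $(E_v,E_w)\geq0$ for $v\neq w$.

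(b) Put $f(l)=(l,Z-l)$. Write $l=l_+-l_-$, with $l_\pm\geq0$ having no common component. Then
\[
f(l)=f(l_+)-(l_-,Z)-(l_-,l_-)+2(l_+,l_-)\geq f(l_+).
\]
By symmetry $f(l_+)=f(Z-l_+)\geq f((Z-l_+)_+)$, and $0\leq(Z-l_+)_+\leq Z$. The second statement follows from $4f(l)=\|Z-2l\|^2-\|Z\|^2$. For a blow up $\sigma$ with new curve $E'$, the value of the new function at $\sigma^*l+aE'$ is $f(l)+a^2\|E'\|^2$.
\end{proof}

\section{Relatively generic vector bundles}

In this section we prove Theorem \textbf{A}.

Since $\tX$ is projective over $R$ with one-dimensional closed fibre, graded prime avoidance gives two sections of powers of an ample bundle which vanish on no $E_v$ and have no common zero on $E$. Their nonvanishing loci $U_1,U_2$ are affine and cover $\tX$. The affine set $U=U_1\cap U_2$ contains the generic point $\eta_v$ of every $E_v$. We compute cohomology with this covering.

Enlarge the given finite set of pairs so that, together with $(Z,\cL)$, it contains $(Z-l,\cL(-l))$ for all $0\leq l\leq Z$. Call the resulting finite set $\Sigma$.

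\begin{definition}
A bundle $G\in\cP$ is \emph{relatively generic} if it minimizes $\sum_{(Z,\cL)\in\Sigma}h^1(Z,G\otimes\cL)$ over $\cP$.
\end{definition}

Such bundles exist, and we fix one. We call a section $a\in\Gamma(U,\mathcal End(G)(-Z_1))$ \emph{admissible} if $a^2=0$ as an endomorphism of $G|_U$.

\begin{lemma}\label{lem:petri}
Let $(Z,\cL)\in\Sigma$ and $\cG=(G\otimes\cL)|_Z$. If $a$ is admissible and $s\in H^0(\cG)$, then $as\in\cG(U)$ has zero class in $H^1(\cG)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a variable. Gluing $G|_{U_1}$ to $G|_{U_2}$ by the automorphism $1+\lambda a$ gives a bundle on $\tX\times\mathbb A^1$. Let $G_c$ be its specialization at $\lambda=c\in R$. The automorphism has determinant one and is the identity on $Z_1$, so $G_c\in\cP$.

Let $P$ be the cokernel of
\[
\partial:(\cG(U_1)\oplus\cG(U_2))[\lambda]\to\cG(U)[\lambda],\qquad\partial(s_1,s_2)=s_1-(1+\lambda a)s_2.
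\]
It is the $H^1$ of a coherent sheaf on $Z\times\mathbb A^1$. Hence it is a finite $R[\lambda]$-module killed by a power of $\m$. Moreover $P/(\lambda-c)P=H^1(Z,G_c\otimes\cL)$.

The module $P$ has a finite filtration whose quotients are $k[\lambda]$, say $\rho$ times, or $k[\lambda]/(f)$ with $f\neq0$. Therefore
\[
h^1(Z,G_c\otimes\cL)=\rho+\ell\big(\ker(\lambda-c:P\to P)\big),
\]
and the kernel is zero unless the residue of $c$ lies in a certain finite subset of $k$. As $k$ is infinite, one value of $c$ makes the kernels vanish for all pairs of $\Sigma$. By the minimality of $G$, they all vanish for $c=0$ as well. Thus $\lambda$ is injective on $P$.

Finally $\partial(s,s)=-\lambda as$. So $as$ is zero in $P$, and hence in $P/\lambda P=H^1(\cG)$.
\end{proof}

\begin{proposition}\label{prop:nofixed}
Let $(Z,\cL)\in\Sigma$ and $\cG=(G\otimes\cL)|_Z$. Assume that for each $E_v\leq Z$ some section of $\cG$ has nonzero restriction to $E_v$. Then $h^1(Z,G\otimes\cL)=h^1((Z)_1,G\otimes\cL)$.
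\end{proposition}

\begin{proof}
Let $\cG'$ be the kernel of $\cG\to\cG|_{(Z)_1}$. We have to show that $H^1(\cG')\to H^1(\cG)$ is zero.

Let $J\subset\cG'(U)$ be the subgroup generated by the elements $as$ of Lemma \ref{lem:petri}. It is an $\cO(U)$-submodule, since multiples of admissible sections are admissible. We claim that $J$ generates $\cG'$ at $\eta_v$ for every $E_v\leq Z$.

Choose $s\in H^0(\cG)$ which is nonzero on $E_v$. It lifts to the first member of a basis $e_1,\dots,e_r$ of $G\otimes\cL$ over the discrete valuation ring $\cO_{\tX,\eta_v}$. Define endomorphisms by
\[
a_j(e_1)=e_j\quad(2\leq j\leq r),\qquad a_1(e_1)=e_1+e_2=-a_1(e_2),
\]
the remaining basis vectors being sent to zero. All of them have square zero, and the vectors $a_j(e_1)$ form a basis. Multiply them by a local equation of $Z_1$ at $\eta_v$, and clear denominators by a function on $U$ which is a unit at $\eta_v$. The resulting sections are admissible, which proves the claim.

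Hence there is a coherent subsheaf $\mathcal J\subset\cG'$ with $\mathcal J(U)=J$ and with $\cG'/\mathcal J$ of finite support. The maps $J\to H^1(\mathcal J)\to H^1(\cG')$ are onto, and $J$ maps to zero in $H^1(\cG)$ by Lemma \ref{lem:petri}.
\end{proof}

\begin{proof}[Proof of Theorem \textbf{A}]
For any $G\in\cP$ and $0\leq l\leq Z$ we have
\begin{align*}
h^0(Z,G\otimes\cL)&\geq h^0(Z-l,G\otimes\cL(-l))\\
&\geq\chi(Z-l,G\otimes\cL(-l))+h^1((Z-l)_1,G\otimes\cL(-l)),
\end{align*}
and in the last line $G$ can be replaced by $G_0$. Now let $G$ be relatively generic, and take $l$ maximal such that the first inequality is an equality. Then the pair $(Z-l,\cL(-l))$ satisfies the assumption of Proposition \ref{prop:nofixed}, so the second inequality is an equality too.
\end{proof}

\section{Modules with many generators}

We first show that, in rank at least two, the existence of the bundles we need depends only on the lattice.

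\begin{proposition}\label{prop:vor}
Let $r\geq2$, and let $\mathcal D$ be a line bundle with $c_1(\mathcal D)=-\frac r2(Z_K+A)$. Then $A$ is short if and only if there is a bundle $F$ of rank $r$ with
\[
\det F\cong\mathcal D,\qquad H^1(\tX,F)=0,\qquad H^0(\tX,F)=H^0(\tX\setminus E,F).
\]
For such a bundle, $H^0(\tX,F)$ is an MCM module of rank $r$.
\end{proposition}

\begin{proof}
Assume that $A$ is short. Choose a cycle $T>0$ such that $\cO(-T)$ is globally generated. Apply Theorem \textbf{A} with $G_0=\mathcal D\oplus\cO^{r-1}$, $Z_1=0$, and the pairs $(T,\cO)$ and $(T,\cO(T))$. We get a bundle $F$ with determinant $\mathcal D$ and
\[
h^1(T,F)=-\min_{0\leq l\leq T}\chi(l,F),\qquad h^0(T,F(T))=\max_{0\leq l\leq T}\chi(l,F(l)).
\]
Both numbers are zero by \eqref{eq:RR}.

For $j\geq0$ the bundle $\cO(-jT)$ is a quotient of a trivial bundle, and $\cO(jT)$ is a subbundle of one. Hence $H^1(T,F(-jT))=0$ and $H^0(T,F((j+1)T))=0$ for all $j\geq0$. The first vanishing gives $H^1(F)=0$ by the theorem on formal functions. The second gives $H^0(F)=H^0(F(jT))$ for all $j\geq0$. Since $T\geq E$, the union of these modules is $H^0(\tX\setminus E,F)$. This is the module of sections of a bundle on the punctured spectrum, so it is reflexive.

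Conversely, if $F$ exists, then $H^1(l,F)=H^0(l,F(l))=0$ for all $l\geq0$. By \eqref{eq:RR} we get $(l,l\pm A)\leq0$ for $l\geq0$. For an arbitrary $l=l_+-l_-$ it follows that
\[
(l,l+A)=(l_+,l_++A)+(l_-,l_--A)-2(l_+,l_-)\leq0.\qedhere
\]
\end{proof}

Let $A\in L$ be a short cycle. Apply Proposition \ref{prop:vor} with $r=2$ and $\mathcal D=\omega_{\tX}(-A)$, and put $M_A=H^0(\tX,F)$.

\begin{proposition}\label{prop:lech}
Let $I$ be an $\m$-primary ideal. Let $\sigma:\tX'\to\tX$ be a sequence of point blow ups such that $I\cO_{\tX'}=\cO_{\tX'}(-Z)$, and let $K_\sigma\geq0$ be the relative canonical divisor. Then
\[
\ell(M_A/IM_A)\geq e(I)-(Z,\sigma^*A+K_\sigma).
\]
\end{proposition}

\begin{proof}
The bundle $F'=\sigma^*F$ has $H^0(F')=M_A$ and $H^1(F')=0$. As $\cO(-Z)$ is globally generated, also $H^1(F'(-Z))=0$. Since $IM_A\subset H^0(F'(-Z))$, formula \eqref{eq:col} gives $\ell(M_A/IM_A)\geq\chi(Z,F')$. We have $\det F'=\omega_{\tX'}(-\sigma^*A-K_\sigma)$, so $\chi(Z,F')=-(Z,Z+\sigma^*A+K_\sigma)$ by \eqref{eq:RR}.
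\end{proof}

\begin{proof}[Proof of Theorem \textbf{B}]
For part 1) take $A\geq E$ from Lemma \ref{lem:short}(a). All coefficients of $\sigma^*A+K_\sigma$ are positive, and $Z$ is antinef and nonzero. Hence $\ell(M_A/IM_A)>e(I)=e(I,M_A)/2$ for every $I$.

For part 2) choose a prime $\mathfrak p$ of the given ring $R$ with $\dim R/\mathfrak p=2$. The normalization $S$ of $R/\mathfrak p$ is a complete normal local domain, finite over $R$. An MCM module over $S$ is MCM over $R$, and lengths over the two rings differ by a constant factor. So it is enough to find the module over $S$, or over a finite \'etale local extension of $S$.

If the residue field is infinite, part 1) applies to $S$. Otherwise apply it to the strict henselization $S^{sh}$. The module obtained descends to a finite \'etale local extension $S'$ of $S$, and the base change $S'\to S^{sh}$ preserves lengths and depth.
\end{proof}

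\section{Optimality of the constant}

In this section we work over $\mathbb C$ and prove Theorem \textbf{C}. The singularities will be cones over curves with large hyperbolic injectivity radius. By the \emph{slopes} of a bundle on a curve we mean the slopes of its Harder--Narasimhan quotients.

\subsection{The curves}

The first lemma is a version of the limit multiplicity estimate of DeGeorge and Wallach \cite{DW}. What matters for us is that it is uniform in the rank.

\begin{lemma}\label{lem:berg}
Let $C$ be a curve of genus $g\geq2$ with injectivity radius $\rho$, and put $\delta(C)=1/(2\log\cosh(\rho/2))$. Every semistable bundle $W$ on $C$ of slope at most $g-1$ satisfies $h^0(W)\leq\delta(C)(g-1)\rk W$.
\end{lemma}

\begin{proof}
Using a Jordan--H\"older filtration we may assume that $W$ is stable. By \cite{NS,Do} it has a Hermitian metric whose curvature is a constant scalar multiple of the hyperbolic area form $dA$.

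Fix $p\in C$ and uniformize $C$ by the unit disc, with $0$ mapping to $p$. The disc $|z|<t=\tanh(\rho/2)$ embeds in $C$, and $dA=4(1-|z|^2)^{-2}dx\,dy$. The pullback of $W$ is a flat unitary bundle tensored with a line bundle of constant curvature. So it has a holomorphic trivialization in which $\|s\|^2=|s(z)|^2(1-|z|^2)^b$, where $b\leq1$ is the slope divided by $g-1$. Since $|s|^2$ is subharmonic, every $s\in H^0(W)$ satisfies
\[
\int_C\|s\|^2dA\ \geq\ |s(0)|^2\int_{|z|<t}\frac{4\,dx\,dy}{1-|z|^2}\ =\ \frac{4\pi}{\delta(C)}\,\|s(p)\|^2.
\]
The evaluation map at $p$ has rank at most $\rk W$. Hence $\sum_i\|s_i(p)\|^2\leq\delta(C)\rk W/4\pi$ for an orthonormal basis $s_i$ of $H^0(W)$. Integrate this over $C$, whose area is $4\pi(g-1)$.
\end{proof}

By Serre duality the same bound holds for $h^1(W)$ when the slope is at least $g-1$. Together with Riemann--Roch, this gives for any bundle $V$:
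\begin{align}
h^0(V)&\leq\big(\max(0,b-g+1)+\delta(C)(g-1)\big)\rk V&&\text{if all slopes are }\leq b,\label{eq:h0}\\
h^1(V)&\leq\delta(C)(g-1)\rk V&&\text{if all slopes are }\geq g-1.\label{eq:h1}
\end{align}

\begin{lemma}\label{lem:curve}
For every integer $a\geq2$ and every $\delta>0$ there are a curve $C$ and a line bundle $\cN$ on it of degree $d\geq a+1$ with the following properties:

(a) $\cN^{2a}\cong\omega_C$, so that $g-1=ad$;

(b) $\delta(C)<\delta$;

(c) every line bundle on $C$ with $s+1$ independent sections has degree at least $s+gs/(s+1)$;

(d) $H^0(\cN^j(p))=0$ for all $1\leq j<a$ and all $p\in C$.
\end{lemma}

\begin{proof}
Surface groups are residually finite. So a curve of genus $a+1$ has an unramified cover, of some degree $d\geq a+1$, which satisfies (b). Its genus is $g=ad+1$. Condition (b) is open in the classical topology of $\mathcal M_g$. It is therefore enough to prove (c) and (d) for a general curve of genus $g$ and any $2a$-th root $\cN$ of $\omega_C$. Part (c) is the Brill--Noether theorem \cite{GH}.

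If (d) fails, then $\cN^j\cong\cO_C(D-p)$ with $D\geq0$ of degree $jd+1$. Thus $\omega_C^j\cong\cO_C(2a(D-p))$, and $C$ carries a meromorphic $j$-differential with $n\leq jd+2\leq g+1-d$ distinct zeros and poles. Only finitely many strata of $j$-differentials arise in this way, and each has dimension at most $2g-1+n$ by \cite[Theorem 1.1]{BCGGM}. Differentials can be rescaled, so the images of these strata in $\mathcal M_g$ have dimension at most $3g-1-d<3g-3$.
\end{proof}

\subsection{The singularities}

Fix such a pair $(C,\cN)$. Let $R$ be the local ring at the vertex of $\Spec\bigoplus_{j\geq0}H^0(\cN^j)$. It is normal, and it is Gorenstein by (a). It is resolved by the total space $\tX$ of $\cN^{-1}$, with exceptional curve $C$ and $\cO_C(-C)=\cN$. By (d) we have $\m=H^0(\cO_{\tX}(-aC))$. On a higher resolution $Z_{max}$ therefore dominates the pullback of $aC$, and since both cycles are antinef,
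\begin{equation}\label{eq:mult}
e(R)\geq a^2d.
\end{equation}

By (d) with $j=a-1$ and Serre duality, $\cN^{a+1}$ is globally generated and $h^0(\cN^{a+1})=d$. Choose $a+1$ linearly independent sections without a common zero. They are elements of $\m$, and they define an exact sequence of bundles
\begin{equation}\label{eq:syz}
0\to\mathcal S\to\cO_{\tX}^{\,a+1}\to\cO_{\tX}(-(a+1)C)\to0.
\end{equation}
Put $S=\mathcal S|_C$. The next lemma uses a standard argument on kernel bundles, cf. \cite{PR}.

\begin{lemma}\label{lem:syz}
All slopes of $S$ are at least $-2d$.
\end{lemma}

\begin{proof}
The bundle $S^\vee$ is globally generated, of rank $a$ and degree $(a+1)d$, and $H^0(S)=0$. Let $Q$ be a quotient bundle of $S^\vee$ of rank $s$, where $0\leq s<a$. We claim that $\deg Q\geq sd$.

If $s>0$, then $s+1$ general sections generate $Q$. Dualizing gives an exact sequence $0\to Q^\vee\to\cO_C^{s+1}\to\det Q\to0$. Since $H^0(Q^\vee)=0$, we get $h^0(\det Q)\geq s+1$. By (c), $\deg Q\geq gs/(s+1)\geq gs/a\geq sd$.

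So the kernel of $S^\vee\to Q$ has slope at most $(a+1-s)d/(a-s)\leq2d$.
\end{proof}

The modules over $R$ need not be graded. We handle this by the elementary modifications of Langton \cite{La}, in the way they are used by Chen and Sun \cite{CS} at a smooth point.

\begin{lemma}\label{lem:langton}
For every nonzero MCM module $M$ there is a bundle $F$ on $\tX$ with $M=H^0(\tX\setminus C,F)$, such that all slopes of $F|_C$ lie in $[ad,(a+1)d]$.
\end{lemma}

\begin{proof}
Start with the reflexive pullback of $M$, and twist it by a multiple of $C$ so that all slopes of $V=F|_C$ are at most $(a+1)d$. Suppose that the last Harder--Narasimhan quotient $V\to Q$ has slope less than $ad$. Then $F'=\ker(F\to Q)$ is a bundle which agrees with $F$ outside $C$, and there is an exact sequence
\[
0\to Q\otimes\cN\to F'|_C\to\ker(V\to Q)\to0.
\]
All slopes of $F'|_C$ are still at most $(a+1)d$, and the degree has grown by $d\rk Q$. The degree cannot exceed $(a+1)d\rk M$, so the procedure stops.
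\end{proof}

\begin{proof}[Proof of Theorem \textbf{C}]
Let $M$ be an MCM module of rank $r>0$. Take $F$ from Lemma \ref{lem:langton} and put $V=F|_C$. Tensoring \eqref{eq:syz} with $F(-2C)$, we see that $\m M$ contains a submodule of $H^0(F(-(a+3)C))$ of colength at most $h^1(\mathcal S\otimes F(-2C))$. Filtering by the order along $C$, we obtain
\[
\nu(M)\leq\sum_{j\leq a+2}h^0(V\otimes\cN^j)+\sum_{j\geq2}h^1(S\otimes V\otimes\cN^j).
\]

The slopes of $V\otimes\cN^j$ are at most $(a+1+j)d$. Hence only the $2a+4$ terms with $j\geq-a-1$ contribute to the first sum. By \eqref{eq:h0} this sum is at most
\[
rd\Big(\frac{(a+3)(a+4)}2+\delta a(2a+4)\Big).
\]

Tensor products of semistable bundles are semistable in characteristic zero. So by Lemma \ref{lem:syz} the slopes of $S\otimes V\otimes\cN^j$ are at least $(a+j-2)d$. This is at least $g-1$ for $j\geq2$, and it exceeds $2g-2$ for $j>a+2$. By \eqref{eq:h1} the second sum is at most $(a+1)\cdot\delta ad\cdot ar$.

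Together with \eqref{eq:mult} this gives
\[
\frac{\nu(M)}{e(M)}\leq\frac{(a+3)(a+4)}{2a^2}+(a+5)\delta.
\]
The right hand side is independent of $M$. It is arbitrarily close to $1/2$ if we first take $a$ large and then $\delta$ small.
\end{proof}

\section{Ulrich modules and the maximal ideal cycle}

We return to an arbitrary normal surface singularity. In this section $\m\cO_{\tX}=\cO_{\tX}(-Z)$ and $e=e(R)=-(Z,Z)$. The resolution factors through a map $\pi:\tX\to Y'$ onto the normalization of $Y$, and $q=\ell(R^1\pi_*\cO_{\tX})$. By Lemma \ref{lem:short}(b), further blow ups do not change $\kappa$.

\begin{proof}[Proof of Theorem \textbf{D}]
\textbf{Part 1).} If $\kappa=0$, then $Z$ is short by Lemma \ref{lem:short}(b). Proposition \ref{prop:lech} with $A=Z$ and $I=\m$ gives $\nu(M_Z)\geq2e=e(M_Z)$. So $M_Z$ is an Ulrich module.

\medskip

\textbf{Part 2).} Let $M$ be an Ulrich module of rank $r$. After further blow ups we may assume that the pullback of $M$ modulo torsion is a vector bundle $F$. It is globally generated, and $H^0(F)=H^0(\tX\setminus E,F)=M$ since $M$ is reflexive. We first prove that
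\begin{equation}\label{eq:closed}
\m^nM=H^0(F(-nZ))\qquad\text{for all }n\geq0.
\end{equation}

If $(x,y)$ is a minimal reduction of $\m$, then $\m M=(x,y)M$. Hence $\gr_\m M$ is a free module of rank $re$, generated in degree zero, over the polynomial ring in the initial forms of $x$ and $y$. In particular its associated primes over $\gr_\m R$ correspond to generic points $\eta$ of the exceptional divisor of $Y$.

Put $M_\eta=\cO_{Y,\eta}\cdot M$. By the previous paragraph, for every $s\in\m^jM\setminus\m^{j+1}M$ there is an $\eta$ with $s\notin\m^{j+1}M_\eta$. By assumption $\cO_{Y,\eta}$ is a discrete valuation ring. It is therefore the local ring of $\tX$ along some $E_v$, and $M_\eta$ is the stalk of $F$ there. Thus $s\notin H^0(F(-(j+1)Z))$. This proves the nontrivial inclusion in \eqref{eq:closed}.

For $n\gg0$ we have $h^1(F(-nZ))=\ell(R^1\pi_*F)=:q_F$, by Serre vanishing on $Y'$. Since $k$ is infinite, we can choose $r$ sections of $F$ which form a basis at the generic point of every $E_v$. The cokernel of the resulting map $\cO^r\to F$ has support finite over $Y'$, so $q_F\leq rq$. By \eqref{eq:col} and \eqref{eq:closed},
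\[
re\binom{n+1}2=\chi(nZ,F)+h^1(F)-q_F\qquad\text{for }n\gg0.
\]
Both sides are polynomials in $n$, so they agree for all $n$. Taking $n=0$ and $n=1$ gives
\[
h^1(F)=q_F\leq rq,\qquad\chi(Z,F)=re.
\]

For $l\geq0$ put $\psi(l)=\chi(l,F(l))$. Then $\psi(Z)=re+r(Z,Z)=0$. Since $H^0(F(l))=H^0(F)$, the module $H^0(l,F(l))$ embeds in $H^1(F)$, and so $\psi(l)\leq rq$. Finally, by \eqref{eq:RR}, for $0\leq l\leq Z$ we have
\[
r\,(l,Z-l)=\psi(Z)-\psi(l)-\psi(Z-l)\geq-2rq.\qedhere
\]
\end{proof}

We will also need the following known fact from the theory of $p_g$-ideals \cite{OWY}.

\begin{lemma}\label{lem:pg}
We have $\chi(Z)\leq1$. If $\chi(Z)=1$, then $Y$ is normal and $R$ has minimal multiplicity; hence $R$ has an Ulrich module by \cite[(2.5)]{BHU}.
\end{lemma}

\begin{proof}
Put $q_n=h^1(\cO(-nZ))$, so that $q_0=p_g$. The bundle $\cO(-nZ)$ has a section vanishing on no $E_v$, hence $q_n\leq q_0$. By \eqref{eq:col}, $\chi(Z)=1-q_0+q_1\leq1$.

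The Koszul complex of a minimal reduction $(x,y)$ shows that, for $n\geq1$, the colength of $(x,y)H^0(\cO(-nZ))$ in $H^0(\cO(-(n+1)Z))$ is $q_{n-1}-2q_n+q_{n+1}$. So the sequence $q_n$ is convex, and it is constant if $q_1=q_0$. In that case $H^0(\cO(-nZ))=(x,y)^{n-1}\m$ for all $n\geq1$. Thus all powers of $\m$ are integrally closed, and $\m^2=(x,y)\m$.
\end{proof}

\begin{example}\label{ex:hyp}
Both hypotheses in the last statement of Theorem \textbf{D} are needed. Consider the cone $\bigoplus_jH^0(\cN^j)$, where $\cN$ has degree one on a complex curve $C$ of genus two.

(a) Let $f,g$ be general binary cubics. The singularity $\{u^2=f(x,y),\ v^2=g(x,y)\}$ is such a cone, with $Z=2C$ and $Y'=\tX$. So $q=0$ and $\kappa=-1$. Its tangent cone is a complete intersection, so it has Ulrich modules by \cite{HUB}.

(b) Let $\cN$ be general. Then $\m$ generates $\cO(-2C)$ up to two reduced base points. Blowing them up gives $Z=2\sigma^*C+E_1+E_2$, for which $\chi(Z)=1$ and $(\sigma^*C,Z-\sigma^*C)=-1$. By Lemma \ref{lem:pg}, $Y$ is normal and Ulrich modules exist, although $\kappa<0$.
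\end{example}

\section{Ulrich modules on generic singularities}

Let $\tX$ be a generic analytic structure on a non-rational graph with rational homology sphere link. We use the following results of Nagy and N\'emethi. They are collected in \cite[\S3]{NN3}; see also \cite{NN2} and \cite[\S\S6--8]{N}.

\begin{itemize}
\item[(G1)] We have $p_g=1-\min\chi$, and the maximal ideal cycle is the largest cycle at which $\chi$ is minimal.
\item[(G2)] Let $T>0$ be a cycle with $\chi(T+l)>\chi(T)$ for all $l>0$. Then $\cO(-T)$ has no fixed components, and $h^1(\cO(-T))=0$.
\item[(G3)] For such a cycle, $\cO(-T)$ can have a base point on $E_v$ only if $(T,E_v)<0$ and $\chi(T+l)=\chi(T)+1$ for some $l\geq E_v$.
\item[(G4)] The blow up of $\tX$ at a generic point of some $E_v$ is again generic.
\end{itemize}

\begin{proof}[Proof of Theorem \textbf{E}]
By (G1)--(G3) we have $\m\cO_{\tX}=\cO(-Z)$ and $h^1(\cO(-Z))=0$. Then $h^1(\cO(-nZ))=0$ for all $n\geq1$, so $q=0$. By Theorem \textbf{D} it remains to show that $Y$ is regular in codimension one.

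Every component of the exceptional divisor of $Y$ is the image of some $E_v$ with $(Z,E_v)<0$. Let $\sigma$ be the blow up of a generic point $p\in E_v$, with new curve $E'$, and put $T=\sigma^*Z+E'$. A cycle $l'>0$ has the form $\sigma^*l+aE'$ with $l\geq0$ and $l_v+a\geq0$, and
\[
\chi(T+l')-\chi(T)=\chi(Z+l)-\chi(Z)+\frac{a(a+3)}2.
\]
If $(l,Z)<0$, this is at least $3-1=2$. Otherwise $l_v=0$, so $a\geq0$. For $a\geq1$ the difference is again at least $2$. For $a=0$ it is positive by the maximality of $Z$, and in this case $(l',T)=0$. By (G2)--(G4), $\cO(-T)$ is globally generated.

It follows that the sections of $\cO(-Z)$ vanishing at $p$ cut out the reduced point $p$. So the fibre of $\tX\to Y$ over the image of $p$ is this reduced point. The map $\tX\to Y'$ is surjective and is an isomorphism near $p$, so the same holds for the finite map $Y'\to Y$. By Nakayama's lemma, $Y'\to Y$ is an isomorphism over a neighbourhood of the image of $p$. Hence $Y$ is smooth there.
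\end{proof}

\begin{example}
Let $\mathcal T$ have a central vertex $E_0$ of weight $-8$, joined to $14$ vertices $E_i$ of weight $-2$. Then
\[
\chi\Big(nE_0+\sum b_iE_i\Big)=4n^2-3n+\sum b_i(b_i-n).
\]
For fixed $n$ the minimum is $4n^2-3n-14\lfloor n^2/4\rfloor$. It equals $0,1,-4,-1,-4,1,0$ for $n=0,\dots,6$, and it is positive for all other $n$. So $Z=4E_0+2\sum E_i$, with $(Z,E_0)=-4$ and $(Z,E_i)=0$, and the assumption of Theorem \textbf{E} holds. For $l=Z/2$ we get $(l,Z-l)=-4$. Thus the generic singularity with this graph, which has $p_g=5$ and multiplicity $16$, has no Ulrich module.
\end{example}

\section{Corollaries of the main results}

\subsection{Elliptic singularities}

A singularity is rational or elliptic if $\chi(l)\geq0$ for all $l\geq0$. This includes all singularities with $p_g\leq1$, and it allows $p_g$ to be arbitrarily large.

\begin{corollary}
Every elliptic singularity has an Ulrich module.
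\end{corollary}

\begin{proof}
Let $\m\cO_{\tX}=\cO(-Z)$. By Lemma \ref{lem:pg} we may assume that $\chi(Z)\leq0$. Then $(l,Z-l)=\chi(l)+\chi(Z-l)-\chi(Z)\geq0$ for $0\leq l\leq Z$, and Theorem \textbf{D} applies.
\end{proof}

\begin{example}
Ulrich modules can fail to exist already for $p_g=2$. On a complex curve $C$ of genus two take distinct points $p_1,p_2,p_3$ and a divisor $D_0$ of degree $4$ with $h^0(D_0-\sum p_i)=0$. Put $D=D_0-\frac12\sum p_i$, and consider the normal graded ring with pieces $R_n=H^0(\lfloor nD\rfloor)$. By \cite{Pi} its exceptional curve consists of $C$, with $(C,C)=-4$, and three $(-2)$-curves $E_i$ meeting $C$. Moreover $p_g=\sum_{n\geq0}h^1(\lfloor nD\rfloor)=2$.

We have $R_1=0$, and $2D$ is an integral very ample divisor of degree $5$. So $\m$ generates $\cO(-Z)$ with $Z=2C+\sum E_i$, and $Y'$ is obtained by contracting the $E_i$. In particular $q=0$. The space $R_2$ embeds $C$, and the quotient of an element of $R_3$ by one of $R_2$ gives a normal coordinate at a general point of $C$. So $Y$ is regular in codimension one. Since $(C,Z-C)=-1$, there is no Ulrich module.
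\end{example}

\subsection{Reduced tangent cones}

For normal rings, the existence of Ulrich modules proved in \cite{IMW2} is a special case of Theorem \textbf{D}. (Over an algebraically closed residue field, \cite{IMW2} gives a module of rank one.)

\begin{corollary}
If the exceptional divisor of $Y$ is generically reduced, then $\kappa=0$, so $R$ has an Ulrich module of rank two.
\end{corollary}

\begin{proof}
The cycle $Z$ has coefficient one on each $E_v$ which is not contracted in $Y'$. Let $0\leq l\leq Z$. Let $l'\in L\otimes\Q$ agree with $l$ on these curves and be orthogonal to the contracted ones. Both $l'$ and $Z-l'$ are numerical pullbacks of effective divisors on $Y'$, so they are effective. They share no uncontracted component, so $(l',Z-l')\geq0$. Hence $(l,Z-l)=(l',Z-l')+\|l-l'\|^2\geq0$.
\end{proof}

\subsection{Modules of finite projective dimension}

The Length Conjecture of \cite{IMW1} was proved in \cite{IMW2} for two-dimensional rings with geometrically reduced exceptional divisor, by tensoring with an Ulrich module. The modules of Theorem \textbf{B} suffice for the same argument. No hypothesis on the ring is then needed, and mixed characteristic is allowed.

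\begin{corollary}
Let $R$ be a Noetherian local ring of dimension two. If $P\neq0$ is a module of finite length and finite projective dimension, then $\ell(P)\geq e(R)$.
\end{corollary}

\begin{proof}
We may assume that $R$ is complete with infinite residue field. It is Cohen--Macaulay by the New Intersection Theorem. Let $F_\bullet$ be the minimal free resolution of $P$, with ranks $\beta_0,\beta_1,\beta_2$. In dimension two, the Euler characteristic $\chi(F_\bullet\otimes M)$ of a finite free complex with finite length homology depends only on the lengths of $M$ at the minimal primes, and it does so linearly; see \cite[Proposition 3.7]{Ku} and \cite[\S5]{IMW2}.

For each minimal prime $\mathfrak p$ take $\ell(R_{\mathfrak p})$ copies of the rank two module of Theorem \textbf{B} over the normalization of $R/\mathfrak p$, and let $M$ be the direct sum. Then $\nu(M)>e(R)$. Since $M$ is MCM, the complex $F_\bullet\otimes M$ is acyclic, and
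\[
2\ell(P)=\chi(F_\bullet\otimes M)=\ell(P\otimes M)\geq\beta_0\,\nu(M)>\beta_0\,e(R).
\]
The dual complex satisfies $\chi(F_\bullet^\vee)=\chi(F_\bullet^\vee\otimes\omega_R)=\ell(\operatorname{Ext}^2(P,\omega_R))=\ell(P)$, so likewise $2\ell(P)>\beta_2\,e(R)$. This settles every case except $\beta_0=\beta_2=1$. In that case $\beta_1=2$, so $P=R/(x,y)$ for a system of parameters, and $\ell(P)=e((x,y))\geq e(R)$.
\end{proof}

\end{document}
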